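# Level statistics for the Kronig–Penney model in a constant electric field and the Sine$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the level statistics of a periodic array of $\delta$-potentials of strength $g$ in a constant electric field $F$, on a half-line. This operator has no random parameter. (1) If $\pi^2/F$ is rational, the high eigenvalues converge to the clock process. (2) If $\pi^2/(3F)$ is well approximated by fractions with prime denominators, then in explicit energy ranges they converge to Sine$_\beta$ with $\beta=4F/g^2$. Hence, for a dense $G_\delta$ set of fields of Hausdorff dimension $2/3$, this one operator has the GOE, GUE or GSE gap distribution along a sequence of energy cutoffs when $g^2=4F$, $2F$ or $F$.

## 1 Introduction

The beta ensembles have a local limit for every $\beta>0$. Killip–Stoiciu [KS] constructed it for the circular ensemble and Valkó–Virág [VV] for the Gaussian one, and Nakano [N] proved that the two limits agree. We call the common limit Sine$_\beta$ and normalize its intensity to $1/2\pi$. It also describes one-dimensional operators whose random coefficients decay like $n^{-1/2}$: see [KS] for CMV matrices, [KVV] for discrete Schrödinger operators and [KN, N] for the continuum. Faster decay gives the clock process. All these proofs use martingales built from the random coefficients.

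The physical question behind level statistics [BGS] concerns one fixed Hamiltonian, with an average over the energy only. In one dimension a random matrix spectrum can be imposed by inverse methods (see the numerical study [UVS]), or by freezing a sample of a random potential. Neither says anything about an operator given in advance.

This paper treats such an operator, the Kronig–Penney crystal in a uniform field. Its spectral type on the whole line was discussed by Ao [Ao] and Buslaev [Bu]. Frank–Larson [FL], using methods of Perelman [Pe], proved that the spectrum is absolutely continuous away from a discrete set when $F\in\pi^2\mathbb Q$. For all $F$ they reduced the eigenvalue equation to a recursion with cubic phases. We know of no earlier rigorous result on the level statistics of this model.

### 1.1 Motivation and set-up

For $F>0$ and real $g\ne0$ let
$$
H=-\frac{d^2}{dx^2}+Fx+g\sum_{n\ge1}\delta(x-n)\qquad\text{on }L^2(0,\infty),
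$$
with the Dirichlet condition at $0$. The spectrum consists of simple eigenvalues $E_1<E_2<\cdots$. Put
$$
\omega=\frac{\pi^2}{3F},\qquad \beta=\frac{4F}{g^2},\qquad e(x)=e^{2\pi ix}.
$$
For large $T$ let $N=\sqrt{T-g}/\pi$. The interval $[T,T+F]$ contains $N+O(1)$ eigenvalues (Lemma 2.2). Choose $E$ uniformly in it and set
$$
\xi_T=\sum_j\delta_{2\pi N(E_j-E)/F}.
$$
The observation point $E$ is the only random quantity. We write $\theta=2\pi(E-g)/F$, which is uniform modulo $2\pi$.

A particle is Bragg reflected wherever its momentum passes through $\pi l$, $1\le l\le N$. The $l$-th reflection has amplitude $\sqrt{2/(\beta l)}$ and phase $e(\omega l^3)e^{-il\theta}$, up to a constant phase. So the crystal acts as a critically decaying potential in which a cubic phase replaces the noise. The arithmetic of $\omega$ decides how good this replacement is.

### 1.2 Result for rational fields

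**Theorem 1.1.** *If $\omega\in\mathbb Q$, then as $T\to\infty$, $\xi_T$ converges in distribution to the clock process $2\pi\mathbb Z+U$, with $U$ uniform on $[0,2\pi]$.*

### 1.3 Results for well approximable fields

We now take limits along a sequence of pairs $(F,T)$ with $T\to\infty$ and $g$ fixed. The field may be fixed, or it may converge to a positive limit, at which $\beta$ is then evaluated.

**(A)** There are primes $p$ and integers $a$, $p\nmid a$, such that along the sequence
$$
\Big|\omega-\frac ap\Big|\le p^{-3},\qquad \frac{T}{p^2}\to0,\qquad \frac{\log T}{\log p}\to2 .
$$

**Theorem 1.2.** *Under (A), $\xi_T$ converges in distribution to Sine$_\beta$.*

Let $\mathcal F$ be the set of $F$ for which $|\omega-a/p|<p^{-3}$ is solvable, with $p\nmid a$, for infinitely many primes $p$. It is a dense $G_\delta$ set, and it has Hausdorff dimension $2/3$ by [BF]. An explicit member is given by $\omega=[0;2,2,7,42,\dots]$. Here each partial quotient after the first is the least integer, not smaller than the current denominator, that makes the next denominator prime.

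**Corollary 1.3.** *Fix $F\in\mathcal F$ and $g\neq0$, and let $s_j=\frac{2}{F}\sqrt{E_j}\,(E_{j+1}-E_j)$ for $E_j>0$. Let $p\to\infty$ through the primes above. For each $r$, the empirical distribution of*
$$
(s_j,\dots,s_{j+r-1}),\qquad 0<E_j\le p^2/\log p,
$$
*converges to the law of $r$ consecutive gaps of Sine$_\beta$ under its Palm measure. For $g^2=4F,\,2F,\,F$ these are the gap laws of the GOE, GUE and GSE.*

**Remark 1.1.** The restriction on the energies cannot be removed. The law of $\xi_T$ is continuous in $F$. By Theorem 1.1, the fields for which the clock process is a limit point therefore form a dense $G_\delta$ set. So for a generic field in the sense of Baire, both the clock process and Sine$_\beta$ are limit points.

### 1.4 A criterion for general fields

For an interval $I\subset(0,1]$ bounded away from $0$, and $\lambda\in\mathbb R$, consider the Weyl sum
$$
Z_N(I,\lambda)=\sum_{l/N\in I}l^{-1/2}e(\omega l^3)\,e^{-il(\theta+\lambda/N)},
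$$
and let $\#I$ be its number of terms. Let $W$ be a complex Brownian motion with $\mathbf E|W_1|^2=1$.

**(G)** Jointly for finitely many $(I,\lambda)$, $Z_N(I,\lambda)$ converges in distribution to $\int_It^{-1/2}e^{-i\lambda t}\,dW_t$.

**(M)** For each $\epsilon>0$ there are $C,c>0$ with $\mathbf E|Z_N(I,0)|^3\le C(\#I/N)^{1+c}$ for all $I\subset(\epsilon,1]$.

**Theorem 1.4.** *Along any sequence satisfying (G) and (M), $\xi_T$ converges in distribution to Sine$_\beta$.*

**Remark 1.2.** We expect Sine$_\beta$ at all high energies for Lebesgue almost every $F$. This is not proved here: $\mathcal F$ has measure zero, and we verify (G) and (M) only under (A).

Theorem 1.4 says that Gaussian behavior of single scattering already determines the spectrum locally. Analyticity in the energy takes the place of the martingales, in two ways. Double scattering is the Riesz projection of the squared modulus of single scattering. The region near the turning point enters only through a bounded analytic function, and a harmonic measure estimate removes it. The second device is in the spirit of Khrushchev's use of Schur functions [Kh].

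Higher orders are handled by a dyadic argument from rough path theory [Ly, Da]. Under (A), the Gaussian behavior comes from the theorems of Deligne and Katz, used as in Kowalski–Sawin [KoS] and Perret-Gentil [PG].

Section 2 collects the basic tools, and Section 3 reduces the eigenvalue equation to a matrix product. Sections 4, 5 and 6 prove Theorem 1.1, Theorem 1.4, and Theorem 1.2 with its corollary, respectively. The quoted results are stated in the Appendix. Constants $C,c$ may change from line to line.

## 2 Preparation

### 2.1 Matrix products

For $|\alpha|<1$ put
$$
A(\alpha)=\begin{pmatrix}0&\alpha\\ \bar\alpha&0\end{pmatrix},\qquad S(\alpha)=\frac{I+A(\alpha)}{\sqrt{1-|\alpha|^2}}\in SU(1,1).
$$
In products, larger indices stand to the left, and a *partial product* is the product over an initial segment. A matrix $\Pi\in SU(1,1)$ acts on the closed unit disc by $\Pi\cdot w=(\Pi_{11}w+\Pi_{12})/(\overline{\Pi_{12}}w+\overline{\Pi_{11}})$. For $|w|=1$,
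$$
|\Pi\cdot w-\Pi\cdot0|=\frac{1}{|\Pi_{11}|^2\,|1+\tau(\Pi)w|},\qquad \tau(\Pi):=\overline{\Pi_{12}/\Pi_{11}}.\tag{2.1}
$$
Suppose the partial products $P_k$ of matrices $G_i$ satisfy $\|P_k^{\pm1}\|\le K$. Then the partial products of any other matrices $\tilde G_i$ satisfy
$$
\|\tilde P_k-P_k\|\le K\big(e^{K^2\sum_i\|\tilde G_i-G_i\|}-1\big).\tag{2.2}
$$
This follows from $P_k^{-1}\tilde P_k=\prod_{i\le k}\big(I+P_i^{-1}(\tilde G_i-G_i)P_{i-1}\big)$.

For a finite sequence $(\alpha_l)$ and an interval $J$ of indices, let
$$
X_J=\sum_{l\in J}\alpha_l,\qquad R_J=\sum_{\substack{l,l'\in J\\ l>l'}}\alpha_l\bar\alpha_{l'},\qquad
Y_J=\prod_{l\in J}(I+A(\alpha_l)),\qquad
\widehat Y_J=\begin{pmatrix}1+R_J&X_J\\ \bar X_J&1+\bar R_J\end{pmatrix}.
$$
Thus $\widehat Y_J$ is the part of $Y_J$ of degree at most two. We omit $J$ when it is the whole index set. If $J$ splits into $J'<J''$, then
$$
R_J=R_{J'}+R_{J''}+X_{J''}\bar X_{J'}.\tag{2.3}
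$$
If $G_{l+1}-G_l=\alpha_l+r_l$ on $J$, summation by parts gives
$$
R_J=\sum_{l\in J}\alpha_l\bar G_l-X_J\bar G_{\min J}-\sum_{l'\in J}\bar r_{l'}\sum_{l\in J,\ l>l'}\alpha_l.\tag{2.4}
$$
Let $\mathcal D_0,\dots,\mathcal D_m$ be the partitions obtained by bisecting the index set repeatedly, until each interval has at most one element. Put
$$
\sigma_j=\sum_{J\in\mathcal D_j}\big(|X_J|^3+|R_J|^{3/2}\big).
$$

**Lemma 2.1.** *(1) There is $\delta_0>0$ such that, if $\sigma:=\sum_j\sigma_j^{1/3}\le\delta_0$, then all partial products of $Y$ are within $C\sigma\le1/4$ of $I$, and $\|Y-\widehat Y\|\le C\sum_j\sigma_j$.*

*(2) Suppose $\sigma_j\le K2^{-cj}$ for all $j$. There are $j_0,K'$, depending only on $K,c$, such that if $m\ge j_0$ the partial products of $Y$ and their inverses are bounded by $K'$, and*
$$
\Big\|Y-\prod_{J\in\mathcal D_j}\widehat Y_J\Big\|\le K'2^{-cj},\qquad j_0\le j\le m.
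$$

*Proof.* (1) The difference $\widehat Y_{J''}\widehat Y_{J'}-\widehat Y_J$ consists of terms of type $XR$ and $RR$. By Young's inequality, its norm summed over $J\in\mathcal D_j$ is at most $C\sigma_{j+1}$.

Let $\eta_j$ be the largest distance from $I$ of a partial product of $(\widehat Y_J)_{J\in\mathcal D_j}$. Suppose $\eta_j\le1/4$. By (2.2), the partial products of even length at level $j+1$ are within $C\sigma_{j+1}$ of the corresponding ones at level $j$. Those of odd length have one more factor $I+O(\sigma_{j+1}^{1/3})$. Hence $\eta_{j+1}\le\eta_j+C\sigma_{j+1}^{1/3}$.

Since $\eta_0\le C\sigma_0^{1/3}$, induction gives $\eta_j\le C\sigma\le 1/4$ for all $j$. At level $m$ we have $\widehat Y_J=Y_J$, and both claims follow.

(2) Choose $j_0$ so that (1) applies inside every $J\in\mathcal D_j$, $j\ge j_0$. Using it in the $2^{j_0}$ intervals of $\mathcal D_{j_0}$ bounds the partial products and their inverses. It also gives $\sum_{J\in\mathcal D_j}\|Y_J-\widehat Y_J\|\le CK2^{-cj}$. Now apply (2.2). ∎

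The product of the $S(\alpha_l)$ equals $Y/\sqrt{\det Y}$, so its partial products are bounded in case (2) as well.

### 2.2 Prüfer phase

From now on we reflect $x\mapsto-x$. The eigenvalue equation becomes
$$
-u''-Fxu+g\sum_{n\le-1}\delta(x-n)u=Eu,\qquad x<0.
$$
Let $u=u_E$ be the solution that is square integrable at $-\infty$. For $y\le0$ not a site of the array and $\kappa>0$, put
$$
b_{y,\kappa}(E)=\frac{u'(y)+i\kappa u(y)}{u'(y)-i\kappa u(y)}.
$$
Since $\operatorname{Im}(u'\bar u)(y)=-\operatorname{Im}E\int_{-\infty}^y|u|^2$, this function is analytic and bounded by $1$ in the upper half-plane. On the real axis it is unimodular. Its argument is twice the Prüfer angle, so it is continuous and increasing in $E$.

We regard $B:=b_{0,\pi N}$ as a function of $\theta$. The atoms of $\xi_T$ are the solutions $\lambda$ of $B(\theta+\lambda/N)=1$. Let $\mathcal N$ be the eigenvalue counting function.

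**Lemma 2.2.** *If $E+Fy\ge1$, the argument of $b_{y,\kappa}$ increases by $2\sqrt{E+Fy}+O(1)$ on $[E,E+F]$. In particular*
$$
\mathcal N(E+F)-\mathcal N(E)=\sqrt E/\pi+O(1),
$$
*and $\mathbf E\,\xi_T(I)\to|I|/2\pi$ for each bounded interval $I$.*

*Proof.* By periodicity of the array, $u_{E+F}(x-1)$ is proportional to $u_E(x)$ for $x<0$. So the number of zeros to the left of $y$ increases by the number of zeros of $u_{E+F}$ in $[y-1,y)$. By Sturm comparison this is $\sqrt{E+Fy}/\pi+O(1)$. Oscillation theory gives the first two claims. The last follows from
$$
\mathbf E\,\xi_T(I)=\frac1F\int_{FI/(2\pi N)}\big(\mathcal N(T+F+t)-\mathcal N(T+t)\big)\,dt .\qquad∎
$$

The next lemma shows that it is enough to know the phase modulo $2\pi$.

**Lemma 2.3.** *Let $\Theta$ be a random continuous, strictly increasing function such that each $e^{i\Theta(\lambda)}$ is uniform and $\xi=\Theta^{-1}(2\pi\mathbb Z)$ has intensity $1/2\pi$. If $\lambda\mapsto B(\theta+\lambda/N)$ converges to $e^{i\Theta}$ in finite-dimensional distributions, then $\xi_T\to\xi$ in distribution.*

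*Proof.* Subdivide a bounded interval $I$ by a grid. For each grid cell, let $\iota$ indicate that $\operatorname{Im}B$ is negative at its left end and positive at its right end. Since $B$ turns counterclockwise, $\iota$ is at most the number of atoms of $\xi_T$ in the cell.

The indicators converge jointly to those defined from $e^{i\Theta}$. As the mesh tends to zero, the sum of the latter tends to $\xi(I)$ almost surely. By Fatou's lemma and Lemma 2.2, the nonnegative variable $\xi_T(I)-\sum\iota$ therefore has mean tending to $0$, when first $T\to\infty$ and then the mesh tends to $0$. So the counts in any finite family of intervals converge jointly. ∎

## 3 Reduction to a product with cubic phases

Fix $\epsilon\in(0,1/2)$ and let $|E-T|\le2F$. In this section constants may depend on $\epsilon$ and $g$, and are locally uniform in $F$. Put
$$
\kappa(x)=\sqrt{E-g+Fx},\qquad \phi(x)=\frac{2}{3F}\kappa(x)^3,\qquad l_0=\lfloor\epsilon N\rfloor,
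$$
so that $\phi'=\kappa$. For $l\geq l_0$, let $y_l\in\mathbb Z+\frac12$ be nearest to the solution of $T-g+Fy=\pi^2(l+\frac12)^2$. These points do not depend on $E$, and $\kappa(y_l)=\pi(l+\frac12)+O(N^{-1})$.

For $l_0<l\le N+2$, the *cell* $C_l$ is the set of integers between $y_{l-1}$ and $y_l$. It has $\asymp N$ sites. The Bragg point $x_l$, defined by $\kappa(x_l)=\pi l$, lies within $O(1)$ of its midpoint. On the cells, $|\kappa^{(i)}|\asymp N^{1-2i}$. Define
$$
\alpha_l(\theta)=e^{i\pi/4}\frac{g}{\sqrt{2Fl}}\,e(\omega l^3)e^{-il\theta},\qquad
\Pi(\theta)=\prod_{\epsilon N<l\le N}S(\alpha_l(\theta)),\qquad b=b_{y_{l_0},\,\pi(l_0+1/2)}.\tag{3.1}
$$

**Proposition 3.1.** *There are real $\Theta_0,\Theta_1$, independent of $E$, with the following property. If the partial products of $\Pi(\theta)$ are bounded by $K$, then*
$$
B(\theta)=e^{i(\Theta_1+N\theta)}\;\Pi(\theta)\cdot w(\theta)+O_K(N^{-1/10}),\qquad w(\theta):=e^{-i(\Theta_0+(l_0+1/2)\theta)}\,b .
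$$

The coefficients (3.1) were found in [Bu, FL]. The recursion in [FL] has an extra phase at each step, bounded there by $O(l^{-3/4})$ and expected to be summable. We need a summable error, so we give a separate proof. Set
$$
\gamma(x)=\frac{g}{2\kappa(x)},\qquad q_n=i\gamma(n)e^{-2i\phi(n)}.
$$

### 3.1 One site

**Lemma 3.2.** *For real $E$ there is a complex function $v$ on the half-integers in $[y_{l_0},0]$ such that*
$$
\binom{v}{\bar v}(n+\tfrac12)=\big(S(q_n)+O(N^{-3})\big)\binom{v}{\bar v}(n-\tfrac12),\qquad
u'+i\kappa u=\kappa^{1/2}e^{i\phi}v\,\big(1+O(N^{-1})\big).
$$
*The second formula also holds at $x=0$, with $v(0):=v(-\frac12)$.*

*Proof.* Let $\kappa_0=\sqrt{E+Fx}$ and $\phi_0=\frac{2}{3F}\kappa_0^3$. By the Airy asymptotics, the equation with $g=0$ has a solution $\zeta$ with
$$
\zeta=\kappa_0^{-1/2}e^{i\phi_0}(1+O(N^{-3})),\qquad \zeta'=i\kappa_0^{1/2}e^{i\phi_0}(1+O(N^{-3})),\qquad \operatorname{Im}(\bar\zeta\zeta')=1.
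$$
Write $u=\operatorname{Im}(z\zeta)$ and $u'=\operatorname{Im}(z\zeta')$, with $z$ constant between sites. At the site $n$, $z$ jumps by $g\,u(n)\bar\zeta(n)$. Hence
$$
z\longmapsto(1-i\gamma(n))z+i\gamma(n)e^{-2i\phi_0(n)}\bar z+O(N^{-3})|z|.
$$
Let $\Gamma=\phi_0-\phi$. Then $\Gamma'=\gamma+O(N^{-3})$, so $\Gamma(n\pm\frac12)=\Gamma(n)\pm\gamma(n)/2+O(N^{-3})$. Put $v=e^{i\Gamma}z$. Since $e^{i\gamma}(1-i\gamma)=1+\gamma^2/2+O(N^{-3})$, the first formula follows. The second follows from the asymptotics of $\zeta$ and $\kappa_0/\kappa=1+O(N^{-2})$. ∎

### 3.2 One cell

In this subsection $X_J,R_J$ are formed from the sequence $(q_n)$.

**Lemma 3.3.** *The partial products of $\prod_{n\in C_l}S(q_n)$ are $I+O(N^{-2/5})$, and*
$$
\prod_{n\in C_l}S(q_n)=S(X_{C_l})+O(N^{-11/10}).
$$

*Proof.* Let $J\subset C_l$ be an interval at distance $d_J$ from $x_l$. The trivial bound, the second derivative test and the Kusmin–Landau inequality give
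$$
|X_J|\le CN^{-1}\min\big(\#J,\ \sqrt N,\ N/d_J\big).\tag{3.2}
$$
Bisect $C_l$ evenly. At a level with intervals of length $\asymp\ell$, (3.2) gives
$$
\sum_{J\in\mathcal D_j}|X_J|^2\le CN^{-2}\Big(N+\sum_{i\ge1}\min\big(\ell^2,\ N^2/(i\ell)^2\big)\Big)\le \frac CN .
$$
By (2.3), $\sum_{J\in\mathcal D_j}|R_J|\le CN^{-1}\log N$. So $\sigma_j\le C(N^{-1}\log N)^{3/2}$ at each of the $O(\log N)$ levels, and Lemma 2.1(1) applies.

The scalar factors of the $S(q_n)$ multiply to $1+\frac12\sum|q_n|^2+O(N^{-2})$. Also $2\operatorname{Re}R_{C_l}+\sum|q_n|^2=|X_{C_l}|^2$. We obtain the first claim, and
$$
\prod_{n\in C_l}S(q_n)=S(X_{C_l})+O\big(|\operatorname{Im}R_{C_l}|+N^{-7/5}\big).
$$
It remains to prove $\operatorname{Im}R_{C_l}=O(N^{-11/10})$. This comes from the approximate symmetry of the cell about $x_l$.

Let $n_l$ be the integer nearest to $x_l$, and put $n^*=2n_l-n$ and $L=N^{3/5}$. Split $C_l$ into the core $|n-n_l|\le L$ and two wings. By (3.2), sums over subintervals of a wing are $O(L^{-1})$, and the sum over the core is $O(N^{-1/2})$. So the cross terms in (2.3) are $O(N^{-11/10})$.

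Put $\psi(x)=2\phi(x)-2\pi lx$, so that $q_n=i\gamma(n)e^{-i\psi(n)}$. We have $\psi'(x_l)=0$, $\psi''\asymp N^{-1}$ and $\psi'''=O(N^{-3})$.

*The core.* Taylor's formula gives $q_{n^*}=q_n+O(LN^{-2})$. Replacing each $q_n$ by $q_{n^*}$ turns $R_{\rm core}$ into its complex conjugate. Thus
$$
\operatorname{Im}R_{\rm core}=O(L^2\cdot N^{-1}\cdot LN^{-2})=O(N^{-6/5}).
$$

*The wings.* Let $t=|n-n_l|$ and $\delta_n=\psi(n+1)-\psi(n)$. Then $|\delta_n|\asymp t/N$ and $|\delta_n|\le\pi+O(N^{-1})$. For $G_n=q_n/(e^{-i\delta_n}-1)$ we have $G_n=O(t^{-1})$ and $G_{n+1}-G_n=q_n+O(t^{-2})$. By (2.4), the two wings together contribute
$$
\operatorname{Im}\sum q_n\bar G_n+O(L^{-2})=-\frac12\sum\gamma(n)^2\cot\frac{\delta_n}{2}+O(N^{-6/5}).
$$
Now $\delta_n+\delta_{n^*}=O(N^{-1})$ and $\gamma(n)^2-\gamma(n^*)^2=O(tN^{-4})$. The terms $n$ and $n^*$ therefore add up to $O(N^{-1}t^{-2}+N^{-3})$. Only $O(1)$ terms, each $O(N^{-2})$, have no partner. So the last sum is $O(N^{-8/5})$. ∎

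### 3.3 Proof of Proposition 3.1

Apply the transformation formula (7.1) with $f=\phi/\pi$. At the Bragg points,
$$
f''(x_m)=\frac{F}{2\pi^2m},\qquad \gamma(x_m)=\frac{g}{2\pi m},\qquad f(x_m)-mx_m=-\omega m^3+\frac{m(E-g)}{F}.
$$
Since $q_n=i\gamma(n)e(-f(n))$, we get
$$
\sum_{y_{l_0}<n<y_l}q_n=\sum_{l_0<m\le l}\alpha_m(\theta)+\eta_l,\qquad \eta_l=O(N^{-1}\log N),\quad\eta_{l_0}=0 .
$$
Hence $X_{C_l}=\alpha_l+\eta_l-\eta_{l-1}$, and
$$
S(X_{C_l})=S(\eta_l)S(\alpha_l)S(\eta_{l-1})^{-1}+O(N^{-3/2}\log N).
$$
By Lemmas 3.2 and 3.3 and (2.2), the matrix that carries $(v,\bar v)$ across $C_l$ is therefore
$$
S(\eta_l)\big(S(\alpha_l)+O(N^{-11/10})\big)S(\eta_{l-1})^{-1}.
$$
The factors $S(\eta_l)$ telescope. The incomplete cell next to $0$ contributes $I+O(N^{-2/5})$. The last complete cell has index $N+O(1)$, and each $S(\alpha_l)$ is $I+O(N^{-1/2})$. By (2.2), the matrix from $y_{l_0}$ to $0$ is $\Pi(\theta)+O_K(N^{-1/10})$.

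By Lemma 3.2, $b$ and $B$ equal $e^{2i\phi}v/\bar v+O(N^{-1})$ at $y_{l_0}$ and at $0$, respectively. Finally $\partial_\theta(2\phi)=\kappa/\pi$, so
$$
2\phi(y_{l_0})=\Theta_0+(l_0+\tfrac12)\theta+O(N^{-1}),\qquad 2\phi(0)=\Theta_1+N\theta+O(N^{-1}).
$$
The action of a bounded set of $SU(1,1)$ on the circle is Lipschitz in both arguments. This completes the proof. ∎

In the rest of the paper, $\mathcal D_j$ is obtained by cutting $(\epsilon,1]$ into $2^j$ equal intervals, and an interval is identified with the set of $l$ such that $l/N$ lies in it. We stop at the first $m$ with $2^m\ge N$. Then $\#J\le3N2^{-j}$ for $J\in\mathcal D_j$.

## 4 Rational fields

*Proof of Theorem 1.1.* Let $d$ be the denominator of $\omega$. Let $\theta$ range over a compact set, modulo $2\pi$, that avoids $\frac{2\pi}{d}\mathbb Z$. Expanding the periodic sequence $e(\omega l^3)$ gives
$$
\alpha_l=l^{-1/2}\sum_{k\bmod d}c_kz_k^l,\qquad z_k=e(k/d)e^{-i\theta}\ne1 .
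$$
Put $G_l=l^{-1/2}\sum_kc_kz_k^l/(z_k-1)$. Then $G_{l+1}-G_l=\alpha_l+O(N^{-3/2})$. The sequence $l\alpha_l\bar G_l$ is $d$-periodic, and its mean $\rho(\theta)$ is continuous in $\theta$. By (2.4),
$$
X_J=O(N^{-1/2}),\qquad R_J=\rho(\theta)\sum_{l\in J}\frac1l+O(N^{-1}).
$$
Thus $\sigma_j\le C2^{-j/2}$. By Lemma 2.1(2), the partial products are bounded and $Y\to\operatorname{diag}(\epsilon^{-\rho},\epsilon^{-\bar\rho})$, uniformly on the compact set. Proposition 3.1 now gives, in probability,
$$
\frac{B(\theta+\lambda/N)}{B(\theta)}=e^{i(1-\epsilon)\lambda}\,\frac{b(\theta+\lambda/N)}{b(\theta)}+o(1).
$$
The argument of $b$ is monotone. By Lemma 2.2, its increment between $\theta$ and $\theta+\lambda/N$ has mean $\epsilon\lambda+o(1)$. Letting $\epsilon\to0$, we find that $B(\theta+\lambda/N)/B(\theta)\to e^{i\lambda}$ in probability.

The shift by $\lambda/N$ changes the law of $\theta$ by $o(1)$ in total variation. So every limit law of $B(\theta)$ is rotation invariant. Lemma 2.3 applies with $\Theta(\lambda)=\lambda-U$. ∎

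## 5 Fields with Gaussian Weyl sums

We compare $H$ with the circular ensemble (7.3). Both involve products of the following kind.

### 5.1 Convergence of the transfer matrices

Let $(\alpha_l)_{\epsilon N<l\le N}$ be random points of the unit disc. Put
$$
X(I,\lambda)=\sum_{l/N\in I}\alpha_le^{-il\lambda/N},\qquad \Pi_\lambda=\prod_lS(\alpha_le^{-il\lambda/N}).
$$
Let $\eta_N$ be a random point of the unit circle. Assume:

1. The law of $(\alpha_l)$ is invariant under $\alpha_l\mapsto e^{ilt}\alpha_l$ for every real $t$.
2. Jointly, $\eta_N\to e^{iU}$ and $X(I,\lambda)\to\sqrt{2/\beta}\int_It^{-1/2}e^{-i\lambda t}dW_t$ in distribution, with $U$ uniform and independent of $W$.
3. $\mathbf E|X(I,0)|^3\le C(\#I/N)^{1+c}$ for all $I\subset(\epsilon,1]$.

**Proposition 5.1.** *For each $\lambda$, the maximal norm of the partial products of $\Pi_\lambda$ is tight. The vector $(\eta_N,\Pi_{\lambda_1},\dots,\Pi_{\lambda_k})$ converges in distribution to a vector $(e^{iU},\Pi^\epsilon_{\lambda_1},\dots,\Pi^\epsilon_{\lambda_k})$ whose law depends only on $\beta,\epsilon$ and the $\lambda_i$.*

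*Proof.* By condition 1, the following estimates do not depend on $\lambda$, and we take $\lambda=0$.

Replace $\alpha_l$ by $e^{ilt}\alpha_l$. As a function of $t$, $R_J$ is then the projection of $|X_J|^2$ onto strictly positive frequencies. By the theorem of M. Riesz, this projection is bounded on $L^s$ of the circle for $1<s<\infty$. It also kills constants. Taking expectations and using condition 1, we get
$$
\Big\|\sum_{J\in\mathcal J}R_J\Big\|_s\le C_s\Big\|\sum_{J\in\mathcal J}|X_J|^2-\nu\Big\|_s\tag{5.1}
$$
for every family $\mathcal J$ of intervals and every constant $\nu$.

Use (5.1) with one interval, $s=3/2$ and $\nu=0$. With condition 3 it gives $\mathbf E\sigma_j\le C2^{-cj}$. So, with probability at least $1-C/K$, we have $\sigma_j\le K2^{-cj/2}$ for all $j$. By Lemma 2.1(2), the partial products of $Y$ and their inverses are tight. Moreover
$$
Y-\prod_{J\in\mathcal D_j}\widehat Y_J\to0
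$$
in probability, when first $N\to\infty$ and then $j\to\infty$.

Fix $J\in\mathcal D_j$ and $j'>j$. Let $\mathcal J$ consist of the intervals of $\mathcal D_{j'}$ inside $J$. By (2.3),
$$
R_J-\sum_{\substack{J_1,J_2\in\mathcal J\\ J_1>J_2}}X_{J_1}\bar X_{J_2}=\sum_{J'\in\mathcal J}R_{J'}.
$$
Use (5.1) with $s=5/4$ and $\nu=\frac2\beta\int_J dt/t$. By conditions 2 and 3, the right side of (5.1) converges to its Gaussian value as $N\to\infty$. That value is $O(2^{-j'/2})$, because the limiting increments are independent.

Thus $Y$ is approximated in probability, to any accuracy and for all large $N$, by fixed polynomials in finitely many $X_{J'}$ and their conjugates. The form of these polynomials does not depend on the coefficients. By condition 2, the joint laws of $\eta_N$ and the matrices $Y$ at $\lambda_1,\dots,\lambda_k$ form a Cauchy sequence in the Prokhorov metric, and the limit is determined by $\beta$ and $\epsilon$. Since $Y^{-1}$ is tight, the same holds for $\Pi=Y/\sqrt{\det Y}$. ∎

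The coefficients of the circular ensemble satisfy conditions 1–3, with $\eta_N=\eta$ as in (7.3). Indeed, they are independent and rotation invariant, with $\mathbf E|\alpha_l|^2=2/(\beta l+2)$ and $\mathbf E|\alpha_l|^4\le Cl^{-2}$.

For the coefficients (3.1), condition 1 holds because $\theta$ is uniform, and condition 3 is (M). Condition 2, with $\eta_N=e^{i(\Theta_1+N\theta)}$, follows from the next lemma.

### 5.2 Behavior of the phases at the two ends

**Lemma 5.2.** *Under (G), $e^{iN\theta}$ is asymptotically uniform and independent of the sums $Z_N(I,\lambda)$.*

*Proof.* Let $k\ne0$ be an integer, and let $\Phi$ be a bounded continuous function of finitely many of the sums. Let $\Phi_s$ be the same function with each $\lambda$ replaced by $\lambda+s$. This replacement amounts to $\theta\mapsto\theta+s/N$, which changes the law of $\theta$ by $O(s/N)$ in total variation. For $s\in2\pi\mathbb Z$ it preserves $e^{ikN\theta}$. Hence, for fixed $n$,
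$$
\mathbf E\big[e^{ikN\theta}\Phi\big]=\mathbf E\Big[e^{ikN\theta}\,\frac1n\sum_{m=1}^n\Phi_{2\pi m}\Big]+o(1).
$$
The Gaussian limit in (G) is stationary in $\lambda$ and its covariances tend to zero, so it is mixing. The average is therefore close to a constant in $L^1$, when first $N\to\infty$ and then $n\to\infty$. Since $\mathbf Ee^{ikN\theta}\to0$, the left side tends to zero. ∎

**Lemma 5.3.** *For each $\lambda$, $|(\Pi^\epsilon_\lambda)_{11}|\to\infty$ in probability as $\epsilon\to0$.*

*Proof.* We may compute with the circular ensemble and $\lambda=0$. Multiplying a partial product $P$ by $S(\alpha_l)$ changes $\log|P_{11}|$ by
$$
-\tfrac12\log(1-|\alpha_l|^2)+\log\big|1+\alpha_l\overline{P_{12}}/P_{11}\big|.
$$
The first terms sum to $\beta^{-1}\log(1/\epsilon)+o(1)$ in probability. By rotation invariance and $|P_{12}|<|P_{11}|$, the second terms are martingale differences with variances at most $\mathbf E|\alpha_l|^2$. Their sum is $O(\sqrt{\log(1/\epsilon)})$ in $L^2$. ∎

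The function $w$ in Proposition 3.1 contains everything that happens near the turning point. It may be correlated with $\Pi$ in an unknown way. The following bound is all we need.

**Lemma 5.4.** *There is an absolute constant $C$ such that, for each $\lambda$, large $N$ and $\delta>0$,*
$$
\mathbf P\big(|1+\tau(\Pi(\theta'))w(\theta')|\le\delta\big)\le C\delta,\qquad\theta'=\theta+\lambda/N .
$$

*Proof.* We have $\tau(\Pi)=-\overline{\Pi^{-1}\cdot0}$. Applying the factors of $\Pi^{-1}$ one at a time gives $\tau(\Pi(\theta))=z^{l_0+1}\tau_{l_0+1}(z)$ with $z=e^{i\theta}$, where
$$
\tau_{\lfloor N\rfloor+1}=0,\qquad \tau_l(z)=\frac{\overline{\alpha_l(0)}+z\tau_{l+1}(z)}{1+\alpha_l(0)\,z\tau_{l+1}(z)}.
$$
Each $\tau_l$ is analytic and bounded by $1$ in the unit disc. Therefore
$$
\tau w=e^{-i\Theta_0}e^{i\theta/2}\,\tau_{l_0+1}(e^{i\theta})\,b
$$
extends analytically to $\operatorname{Im}\theta>0$, with $|\tau w|\le e^{-\operatorname{Im}\theta/2}$.

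The function $\operatorname{Re}\frac{\delta}{1+\delta+\tau w}$ is bounded, positive and harmonic there. It is at least $1/2$ wherever $|1+\tau w|\le\delta$, and at most $\delta/(1-e^{-1/2})$ on the line $\operatorname{Im}\theta=1$. By the Poisson formula, the set $\{|1+\tau w|\le\delta\}$ has measure at most $C\delta$ in each real interval of length $2\pi$. ∎

### 5.3 Proof of Theorem 1.4

By Propositions 3.1 and 5.1, in probability,
$$
B(\theta+\lambda/N)=\eta_Ne^{i\lambda}\,\Pi_\lambda\cdot w(\theta+\lambda/N)+o(1).
$$
By (2.1) and Lemma 5.4,
$$
\mathbf P\big(|\Pi_\lambda\cdot w-\Pi_\lambda\cdot0|>\delta\big)\le\mathbf P\big(|(\Pi_\lambda)_{11}|\le\delta^{-1}\big)+C\delta.\tag{5.2}
$$
Let $N\to\infty$, then $\epsilon\to0$, then $\delta\to0$. By Proposition 5.1 and Lemma 5.3, the finite-dimensional laws of $B(\theta+\lambda/N)$ are arbitrarily well approximated by those of
$$
e^{iU}e^{i\lambda}\,\Pi^\epsilon_\lambda\cdot0 .\tag{5.3}
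$$

The phase function (7.3) of the circular ensemble also has the form $\eta e^{i\lambda}\Pi_\lambda\cdot w$. There $w$ is unimodular and independent of $\Pi_\lambda$, and $\tau(\Pi_\lambda)$ has a rotation invariant law. So (5.2) holds for it too, and it is approximated by the same process (5.3).

The two phase functions therefore have the same finite-dimensional limit, namely $e^{i(\Psi(\lambda)+U)}$ from the Appendix. Lemma 2.3 completes the proof. ∎

## 6 Well approximable fields

### 6.1 Proof of Theorem 1.2

We verify (G) and (M). By (A), $N/p\to0$ and $N=p^{1+o(1)}$. Write $-\theta/2\pi\equiv(h+s)/p\pmod 1$, where $h$ is uniform on $\mathbb F_p$, $s$ is uniform on $[0,1)$, and the two are independent. For $I\subset(\epsilon,1]$ put
$$
\chi_l=\mathbf 1_I(l/N)\,l^{-1/2}\,e\big((\omega-a/p)l^3\big)\,e^{-il\lambda/N}.
$$
Since $|\omega-a/p|N^3\le1$, the supremum and total variation of $\chi$ are $O(N^{-1/2})$. Fourier inversion on $\mathbb F_p$ expresses the Weyl sum through the Birch sums $\mathcal B$ of the Appendix:
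$$
Z_N(I,\lambda)=\sum_{m\in\mathbb F_p}c_m\,\mathcal B(h+m),\qquad c_m=p^{-1/2}\sum_l\chi_l\,e\Big(\frac{l(s-m)}{p}\Big).
$$
Partial summation gives, uniformly in $s$ and $I$,
$$
\max_m|c_m|\le C\sqrt{N/p}\to0,\qquad \sum_m|c_m|\le C\sqrt{p/N}\,\log p=p^{o(1)}.\tag{6.1}
$$
For two choices $(I,\lambda)$ and $(I',\lambda')$, orthogonality and $2N<p$ give
$$
\sum_mc_m\overline{c'_m}=\sum_l\chi_l\overline{\chi'_l}\longrightarrow\int_{I\cap I'}e^{-i(\lambda-\lambda')t}\frac{dt}{t},\qquad \sum_mc_mc'_m=0.\tag{6.2}
$$

Fix $s$ and consider any fixed mixed moment in $h$ of the sums and their conjugates. By (7.2) and (6.1), it differs by $p^{-1/2+o(1)}$ from the same moment of the model sums $\sum_mc_m\Xi_m$. The $\Xi_m$ are independent and bounded, with mean $0$ and variance $1$. By (6.1) and (6.2), the cumulants of the model sums of order at least three tend to $0$, and their covariances converge to those in (G). The method of moments proves (G).

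For (M), put $\ell=\#I/N$ and $Z=Z_N(I,0)$. Orthogonality gives $\mathbf E|Z|^2\le C\ell$.

If $\#I\ge N^{3/5}$, the comparison above gives
$$
\mathbf E|Z|^4\le C\ell^2+p^{-1/2+o(1)}\le C\ell^{6/5}.
$$
So $\mathbf E|Z|^3\le C\ell^{11/10}$ by the Cauchy–Schwarz inequality.

If $1\le\#I<N^{3/5}$, Weyl's inequality bounds the unweighted sum over each subinterval by $N^{9/20+o(1)}$. Partial summation gives $|Z|\le CN^{-1/25}$. Since $\ell\ge1/N$,
$$
\mathbf E|Z|^3\le CN^{-1/25}\ell\le C\ell^{1+1/25}.
$$
Thus (M) holds, and Theorem 1.4 applies. ∎

### 6.2 Proof of Corollary 1.3

Let $T_p=p^2/\log p$ and fix $\delta>0$. Every sequence $T\in[\delta T_p,T_p]$ satisfies (A). So the convergence in Theorem 1.2 is uniform over this range.

Take $\Phi\in C_c([0,\infty)^r)$, and $\varrho\in C_c(\mathbb R)$ with $\varrho\ge0$ and $\int\varrho=1$. Put
$$
\mathcal G(\xi)=\sum_{x\in\xi}\varrho(x)\,\Phi(\text{the }r\text{ gaps following }x).
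$$
This functional is continuous at simple configurations and is bounded by $C\xi(\varrho)$. The variables $\xi_T(\varrho)$ converge in distribution and, by Lemma 2.2, their means converge to the mean of the limit. So they are uniformly integrable. Consequently $2\pi\,\mathbf E\mathcal G(\xi_T)$ converges to the Palm expectation of $\Phi$ for Sine$_\beta$.

Cover $[\delta T_p,T_p]$ by consecutive intervals $[T,T+F]$, and add up the quantities $2\pi N\,\mathbf E\mathcal G(\xi_T)$. By the definition of $\xi_T$, each eigenvalue $E_j$ in this range contributes $\Phi(s_j,\dots,s_{j+r-1})+o(1)$, apart from $O(\sqrt{T_p})$ eigenvalues near its two ends.

By Lemma 2.2, the sum of the $N$'s is asymptotic to the number of eigenvalues in the range. The eigenvalues below $\delta T_p$ form a fraction $\delta^{3/2}+o(1)$ of those below $T_p$. Let $\delta\to0$. The limit is a probability measure, so vague convergence implies weak convergence. ∎

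## 7 Appendix

We state the quoted results in the form used above.

**Exponential sums** [GK, Theorems 2.1 and 2.2]. If $f'$ is monotone and stays at distance at least $\delta$ from $\mathbb Z$ on an interval $J$, then $\sum_Je(f(n))=O(\delta^{-1})$. If $f''\asymp\mu$ on $J$, the sum is $O(|J|\mu^{1/2}+\mu^{-1/2})$.

**Van der Corput's transformation** [KV, Chapter III, §1]. Let $cN\le y'-y\le CN^2$. On $[y,y']$ suppose that
$$
f''\asymp N^{-1},\qquad f'''=O(N^{-3}),\qquad f''''=O(N^{-5}),\qquad \gamma^{(i)}=O(N^{-1-2i})\quad(i=0,1,2).
$$
Suppose also that $f'(y)$ and $f'(y')$ are at distance at least $1/4$ from $\mathbb Z$. With $f'(x_m)=m$,
$$
\sum_{y<n\le y'}\gamma(n)e(f(n))=e^{i\pi/4}\sum_{f'(y)<m<f'(y')}\frac{\gamma(x_m)}{\sqrt{f''(x_m)}}\,e\big(f(x_m)-mx_m\big)+O\Big(\frac{\log N}{N}\Big).\tag{7.1}
$$

**Weyl's inequality** [Va, Lemma 2.4]. Let $P$ be a real cubic polynomial whose leading coefficient is within $p^{-2}$ of the reduced fraction $a/p$. For each $\delta>0$, a sum of $e(P(l))$ over $Q$ consecutive integers is
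$$
O_\delta\big(Q^{1+\delta}(p^{-1}+Q^{-1}+pQ^{-3})^{1/4}\big).
$$

**Birch sums.** For a prime $p>7$ and $p\nmid a$, define the real numbers
$$
\mathcal B(h)=p^{-1/2}\sum_{l\in\mathbb F_p}e\big((al^3+hl)/p\big).
$$
Let $(\Xi_m)_{m\in\mathbb F_p}$ be independent, with the semicircle law on $[-2,2]$. For all $m_1,\dots,m_r\in\mathbb F_p$,
$$
\Big|\frac1p\sum_{h\in\mathbb F_p}\prod_{i=1}^r\mathcal B(h+m_i)-\mathbf E\prod_{i=1}^r\Xi_{m_i}\Big|\le C_r\,p^{-1/2},\tag{7.2}
$$
where $C_r$ depends only on $r$. This follows from Deligne's Riemann hypothesis over finite fields and Katz's determination of the monodromy group, which is $SL_2$ [Ka]. See [KoS, §2] for Birch sums, and [FKM, PG] for sums of products in general. The result is usually written for $a=1$. It holds for every nontrivial additive character, and a general $a$ amounts to changing the character.

**The circular ensemble** [KS]. Let $\alpha_1,\dots,\alpha_{N-1}$ be independent and rotation invariant, with $|\alpha_l|^2\sim\mathrm{Beta}(1,\beta l/2)$, and set $\alpha_N=0$. Let $\eta$ be uniform on the circle and independent of them. The solutions $\lambda/N$ modulo $2\pi$ of
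$$
\eta\,e^{i\lambda}\Big(\prod_{l=1}^{N}S(\alpha_le^{-il\lambda/N})\Big)\cdot1=1\tag{7.3}
$$
form the circular $\beta$-ensemble with $N$ points. As $N\to\infty$, the left side converges in finite-dimensional distributions to $e^{i(\Psi(\lambda)+U)}$. Here $\Psi$ is continuous and strictly increasing, $\mathbf E\Psi(\lambda)=\lambda$, and $U$ is uniform and independent of $\Psi$ (see also [KN]). By [N], the process $\{\lambda:\Psi(\lambda)+U\in2\pi\mathbb Z\}$ is also the bulk limit of the Gaussian $\beta$-ensemble.
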